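\documentclass{scrarticle}

\usepackage[colorlinks=true,linkcolor=teal,citecolor=teal]{hyperref}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Construction}[Theorem]{Construction}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CI}{\mathbb{C}_{\infty}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\uM}{\underline{\mathsf{M}}}
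\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\coker}{coker}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Triv}{\mathrm{Triv}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Bet}{\mathrm{Bet}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\fib}{\varpi}

\numberwithin{equation}{section}

\title{A Birch--Swinnerton-Dyer formula for Anderson motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{center}\textsc{Abstract}\end{center}
The $L$-series of an Anderson $A$-motive over a global function field is an entire function of a variable $T$. We determine its order of vanishing at $T=1$, and at every other algebraic point, with no hypothesis on the coefficient ring, the rank, the weights, the reduction or the uniformizability of the motive. Each simple constituent contributes the dimension of a Selmer space of rational differentials, which is dual to a class module, and a term accounting for trivial zeros. It follows that only finitely many zeros are algebraic. For the proof we introduce horizontal Taelman units, establish their class formula, and control the kernel of their regulator by Mahler's method.

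\tableofcontents

\section{Introduction}
For an abelian variety $\mathcal{A}$ over $\bQ$, the conjecture of Birch and Swinnerton-Dyer predicts that $L(\mathcal{A},s)$ vanishes at $s=1$ to order $\rk\mathcal{A}(\bQ)$. The Barsotti--Weil formula turns this rank into that of an extension group. In this form the prediction extends to any motive $M$ (\emph{cf.} \cite{bloch-kato}):
\begin{equation}\label{eq:BK}
\ord_{s=0}L(M,s)=\dim H^1_f(M^{\vee}(1))-\dim H^0(M^{\vee}(1)).
\end{equation}
It comes with the expectation that regulators and height pairings are non-degenerate.

This paper proves a counterpart of \eqref{eq:BK} in function field arithmetic. Let $\bF$ be a finite field of characteristic $p$ with $q$ elements, and let $K$ be the function field of a geometrically irreducible smooth projective curve over $\bF$. We fix a place $\infty$ of $K$ and write $A$ for the ring of functions regular elsewhere. We let $\CI$ be the completion of an algebraic closure of $K_\infty$, and
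\[
k:=\text{the algebraic closure of }K\text{ in }\CI .
\]
Let $F$ be a finite extension of $K$ with ring of integers $\cO_F$. An $A$-motive $\uM$ over $F$ has an $L$-series $L(\uM,T)\in K[\![T]\!]$. It is an Euler product over the primes of $\cO_F$ (see Subsection~\ref{subsec:recollection}) and defines an entire function on $\CI$.

Its behavior at $T=1$ is understood at two opposite ends. If $\uM$ is effective, then $L(\uM,T)$ is a polynomial computed by a finite matrix \cite{taguchi-wan,anderson-L,boeckle-pink}. The resulting analytic ranks are studied for twisted Carlitz modules in \cite{grishkov-logachev}. If $\uM$ is dual to the motive of an Anderson module, then the Euler product converges at $T=1$ to a nonzero value, given by the class formula \cite{taelman-L,fang,ANT,CGL}. More generally, Gazda proved that the regulator of a uniformizable $A$-motive of negative weights is an isomorphism \cite{gazda-regulators}. He also showed that, for uniformizable abelian Anderson modules with good reduction, his motivic cohomology recovers Taelman's units and class module \cite{gazda-BW}. Special values of $L$-functions of shtukas were related to extension groups by V.~Lafforgue \cite{lafforgue}.

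Between the two ends lies the central case, such as $\underline{\Hom}(\underline{M}(E),\underline{M}(E'))$ for two Drinfeld modules of the same rank. There the motive is not effective and the Euler product diverges at $T=1$. We know of no published formula for the order of vanishing in this range.

To state ours, we read an $A$-motive as a system of Mahler equations. After restricting the base to a polynomial ring $\bF[\theta]$ and extending the coefficients to $k$, it becomes the space $M=k(\theta)^r$, with the lattice $M_{\cO}=k[\theta]^r$ and the $k$-linear operator
\begin{equation}\label{eq:tau}
\tau v:=\Phi(\theta)\,v(\theta^q).
\end{equation}
The only possible finite pole of the matrix $\Phi$ is a point $t\in k$ with $|t|>1$. We call such an object a \emph{Mahler motive} (Definition~\ref{def:mahler-motive}). The series $L(\uM,T)$ is exactly the product of the $L$-series of the simple constituents of $M$, so we may assume that $M$ is simple.

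Put $z:=1/\theta$ and let $\lambda\in k^{\times}$. For a vector space $X$ with a given operator $u$, we write $X_\lambda:=\bigcup_n\ker(1-\lambda u)^n$. Our formula involves the following spaces.
\begin{enumerate}[label=$\bullet$]
\item \emph{The Selmer space.} Let $\fc$ be the Cartier operator. The operator $\tau^{\star}\omega:=\fc(\omega\Phi)$ acts on row vectors of rational differentials having no pole in $\overline{\bF}$. We let $\Sel(M)$ be the largest finite-dimensional $k$-subspace which $\tau^{\star}$ maps onto itself. As Cartier-invariant differentials are the logarithmic ones, $\Sel(M)_1$ plays the role of $H^1_f(M^\vee(1))$. The space $\Sel(M)$ is dual to a class module and is computed by linear algebra over $k$ (Proposition~\ref{prop:duality}).
\item \emph{The trivial classes.} The series $L(M,T)$ is the Fredholm determinant of the operator induced by $\tau$ on a Banach space $B$ of series in $z$. We let $\Triv_\lambda(M)\subset B_\lambda$ consist of the classes built from the periods of $M$ itself, that is, from solutions of systems in the tensor category generated by $M$ and the constant systems (Definition~\ref{def:trivial}).
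\end{enumerate}
Residues define a pairing $\langle\,,\rangle_\lambda:\Sel(M)_\lambda\times\Triv_\lambda(M)\to\CI$, which we extend $\CI$-bilinearly.

\begin{Theorem}\label{thm:main}
Let $M$ be a simple Mahler motive, for instance a simple constituent of an arbitrary $A$-motive over $F$. For every $\lambda\in k^\times$,
\[
\ord_{T=\lambda}L(M,T)=\dim_k\Sel(M)_\lambda+\dim_{\CI}\Triv_\lambda(M)-\rk\,\langle\,,\rangle_\lambda .
\]
\end{Theorem}

The last two terms count the trivial zeros that the Selmer space does not already see. The next result describes the trivial classes locally. Let $\Bet_\lambda:=(k(\!(z)\!)^r)_\lambda$. This space has dimension at most $r$ and stands for the Galois invariants of the Betti realization. Let $\Hdg_\lambda\subset\CI\otimes_k\Bet_\lambda$ consist of the series converging on $|\theta|>1$. These are the Hodge classes, which over number fields account for the poles of the $\Gamma$-factor. Let $\Bad$ be the space of principal parts of elements of $M$ at the points of $\overline{\bF}$, with the operator induced by $\tau$. Finally, let $\delta$ be the leading coefficient of $\det\Phi$ at $\theta=\infty$.

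\begin{Theorem}\label{thm:local}
Let $M$ be simple, and assume that $\Phi$ has a pole at $t$. Assume further that $\ord_t\det\Phi\neq0$, or that $\lambda^r\delta$ is not a root of unity, or more generally that the Galois group of $(M,\lambda\tau)$ contains a homothety $\neq1$. Then $\Triv_\lambda(M)$ embeds in $\Hdg_\lambda\oplus(\CI\otimes_k\Bad_\lambda)$. If moreover the lattice $M_\cO$ is maximal and $\Hdg_\lambda=0$, then
\[
\ord_{T=\lambda}L(M,T)=\dim_k\Sel(M)_\lambda .
\]
\end{Theorem}

In the absence of homotheties, the Galois group may have non-split extensions of the trivial representation by the standard one, since the characteristic is positive. Theorem~\ref{thm:main} covers this case too, and such extensions are counted among the trivial classes.

\begin{Corollary}\label{cor:finite}
For every $A$-motive $\uM$ over $F$, all but finitely many zeros of $L(\uM,T)$ are transcendental over $K$.
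\end{Corollary}

The leading coefficient is given by a class formula valid in all weights. In Section~\ref{sec:units} we define a free $k[T]$-module of \emph{horizontal units}, of rank $d\leq r$, and their regulator $R(T)$. The latter is a $d\times d$ matrix of entire functions with $R(0)=1$.

\begin{Theorem}\label{thm:class}
For every Mahler motive $M$,
\[
L(M,T)=\det\bigl(1-T\tau^{\star}\mid\Sel(M)\bigr)\cdot\det R(T).
\]
\end{Theorem}

The proof of Theorem~\ref{thm:main} consists in showing that the Taylor expansion of $R(T)$ at $\lambda$ is generic, apart from the coefficients imposed by the periods of $M$. This is a maximal non-degeneracy statement of the kind expected for derived heights \cite{bertolini-darmon}. Several ingredients have a history. Units with a variable are due to Angl\`es and Tavares Ribeiro \cite{AT}. A regulator of reduced size was proposed by Taelman \cite{taelman-conj}, see also the introduction of \cite{gazda-regulators}. Denis brought Mahler's method to function field periods \cite{denis}, and our only transcendence input is Fernandes's version of Nishioka's theorem \cite{fernandes}. Deducing ranks from algebraic independence is the structural rank principle, \emph{cf.} \cite{roy}. Our Kummer theory follows the pattern of Papanikolas \cite{papanikolas} and Hardouin \cite{hardouin}. Unlike theirs, it must treat a non-semisimple deformation of $M$, and cannot rely on a central $\mathbb{G}_m$. We do not address the multiplicities of transcendental zeros, nor the $v$-adic $L$-series of \cite{caruso-gazda}.

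Section~\ref{sec:generalities} sets up Mahler motives. Section~\ref{sec:units} proves Theorem~\ref{thm:class}, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. Theorem~\ref{thm:local} and Corollary~\ref{cor:finite} are obtained in Section~\ref{sec:trivial}.

\section{Generalities on Mahler motives}\label{sec:generalities}
\subsection{Recollection}\label{subsec:recollection}
Let $t\in k$ satisfy $|t|>1$, and put $t_i:=t^{q^i}$ for $i\in\bZ$. These points are pairwise distinct. We call the points of $\overline{\bF}\subset k$ \emph{constant}.

\begin{Definition}[Mahler motives]\label{def:mahler-motive}
A \emph{Mahler motive} is a space $M=k(\theta)^r$, with the lattice $M_\cO=k[\theta]^r$ and an operator \eqref{eq:tau}, where $\Phi$ has entries in $k[\theta][(\theta-t)^{-1}]$ and $\det\Phi$ has no zero in $k\setminus(\overline{\bF}\cup\{t\})$. Its $L$-series is
\[
L(M,T):=\prod_f\det\nolimits_k\bigl(1-T\tau\mid M_\cO/fM_\cO\bigr)^{-1},
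\]
where $f$ runs over the monic irreducible polynomials of $\bF[\theta]$. We call $M$ \emph{simple} if it has exactly two $\tau$-stable $k(\theta)$-subspaces. We call $M_\cO$ \emph{maximal} if no strictly larger lattice makes $(M,\tau)$ a Mahler motive.
\end{Definition}

A $\tau$-stable subspace of $M$ meets $M_\cO$ in a direct summand. In an adapted basis $\Phi$ is block triangular, and its diagonal blocks define Mahler motives. Hence $L(M,T)$ is the product of the $L$-series of the simple constituents of $M$, endowed with the induced lattices.

\begin{Construction}[The Mahler motive of an $A$-motive]
Let $\fj\subset A\otimes_{\bF}\cO_F$ be the kernel of the multiplication map. Recall that an $A$-motive $\uM$ over $F$ is a finite projective $A\otimes_\bF F$-module $\mathsf{M}$ with an isomorphism $\tau^*\mathsf{M}[\fj^{-1}]\to\mathsf{M}[\fj^{-1}]$, where $\tau$ is the $A$-linear $q$-Frobenius. We fix a model, that is, a finitely generated $A\otimes_\bF\cO_F$-submodule $\mathsf{M}_\cO$ which generates $\mathsf{M}$ and satisfies $\tau\mathsf{M}_\cO\subset\mathsf{M}_\cO[\fj^{-1}]$. We set
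\[
L(\uM,T):=\prod_{\fp}\det\nolimits_K\bigl(1-T\tau\mid K\otimes_A\mathsf{M}_\cO/\fp\mathsf{M}_\cO\bigr)^{-1}.
\]
The standard choice is the maximal model of \cite{gazda-integral}, as in \cite{caruso-gazda}. Our results hold for any model.

Choose a nonconstant $u\in A$. Write $u=\theta^{p^e}$ in $F$ with $e$ maximal, and put $t:=u^{1/p^e}\in k$. Then $\cO_F$ is finite free and generically \'etale over $\bF[\theta]$. The module $K\otimes_A\mathsf{M}_\cO$ is torsion-free, hence projective, over the Dedekind domain $K\otimes_\bF\cO_F$. So $M_\cO:=k\otimes_A\mathsf{M}_\cO$ is finite free over $k[\theta]$. The zero locus of $\fj$ lies above $\theta=t$. Away from it, the linearization of $\tau$ over $k[\theta]$ is bijective except above finitely many primes of $\bF[\theta]$, namely those which are bad for the model or ramify in $F$. We thus obtain a Mahler motive $M$. Since $\tau$ is nilpotent on the kernel of $M_\cO/fM_\cO\to\bigoplus_{\fp\mid f}M_\cO/\fp M_\cO$, we have $L(M,T)=L(\uM,T)$.
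\end{Construction}

From now on $M$ is a Mahler motive, $h\geq0$ is the order of the pole of $\Phi$ at $t$, and unlabelled tensor products are over $k$.

\begin{Lemma}\label{lem:orbit}
Let $\Sigma\subset k$ be finite. Assume that $x\in\Sigma\Leftrightarrow x^q\in\Sigma$ for all nonconstant $x\neq t$. Then $\Sigma\subset\overline{\bF}$.
\end{Lemma}
\begin{proof}
Let $x\in\Sigma$ be nonconstant. One of the infinite sets $\{x^{q^i}\}_{i\geq0}$ and $\{x^{q^i}\}_{i<0}$ avoids $t$, and is then contained in $\Sigma$.
\end{proof}

\subsection{The trace formula}
Fix $\rho\in|\CI^\times|$ with $1<\rho<|t|$. Let $B$ be the Banach space of series $\sum_{j\geq1}b_jz^j$, with $b_j\in\CI^r$, which converge on $|\theta|\geq\rho$. For $b\in B$, let $\bar\tau b\in B$ be the part with negative powers of $\theta$ in the Laurent expansion of $\tau b$ on the circle $|\theta|=\rho$.

The expansion of $(\theta-t)^h(\tau b-\bar\tau b)$ on this circle has no negative powers of $\theta$, and only finitely many positive ones. Hence $\bar\tau b$ is the unique element of $B$ such that
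\begin{equation}\label{eq:taubar}
\tau b-\bar\tau b\in(\theta-t)^{-h}\CI[\theta]^r.
\end{equation}

\begin{Proposition}\label{prop:trace}
The series $L(M,T)$ is entire, and $\ord_{T=\lambda}L(M,T)=\dim_{\CI}B_\lambda$ for all $\lambda\in\CI^\times$.
\end{Proposition}
\begin{proof}
Write $\Phi=\sum_{n\geq0}\phi_n\theta^n$ on $|\theta|\leq\rho$, with supremum norm $\|\Phi\|$. The block matrix of $\bar\tau$ is $(\phi_{qj-i})_{i,j\geq1}$. In an orthonormal basis its $(i,j)$ block has norm at most $\|\Phi\|\rho^{-(q-1)j}$, and it vanishes for $i>qj$. So $\bar\tau$ is completely continuous, of norm at most $\|\Phi\|$.

When $\Phi$ is a polynomial matrix, Anderson's trace formula (\cite{anderson-L}, \cite[\S8.3]{boeckle-pink}) says that the Euler product equals $\det(1-T\bar\tau)$. In general, approximate $\Phi$ by its Taylor polynomials. Both sides converge coefficientwise, the determinant by \cite[Proposition~8]{serre}. Hence $L(M,T)=\det(1-T\bar\tau)$. A Fredholm determinant is entire, and its orders of vanishing are the dimensions of the generalized eigenspaces \cite[Propositions~7 and~12]{serre}.
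\end{proof}

\subsection{The Selmer space}
The Cartier operator $\fc$ sends $\sum_{j=1}^{q}f_j(\theta^q)\theta^{j-1}d\theta$ to $f_q(\theta)d\theta$. For $x\in k$, it sends $(\theta-x)^{j-1}d\theta$ to $(\theta-x^q)^{j/q-1}d\theta$ if $q\mid j$, and to zero otherwise. So $\fc(\eta)$ is regular at $x^q$ when $\eta$ is regular at $x$. Moreover, $\tau^\star\omega=\fc(\omega\Phi)$ satisfies
\begin{equation}\label{eq:adjoint}
\res_{x^q}(\tau^\star\omega\cdot v)=\res_x(\omega\cdot\tau v)
\end{equation}
for $x\in k\cup\{\infty\}$ and any vector $v$ of Laurent series at $x^q$.

\begin{Definition}[Selmer space]
Consider the row vectors of rational differentials with no constant pole. We let $\Sel(M)$ be the sum of all finite-dimensional $k$-spaces $X$ of such vectors with $\tau^\star X=X$.
\end{Definition}

If such a space $X$ has a pole at $x^q$, then it has a pole at $x$, or $x=t$. As $X$ has finitely many poles, its finite poles are among the $t_i$ with $i\geq1$. For $\omega\in\Sel(M)$ and $b\in B\oplus\CI[\theta]^r$ we set
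\[
\langle\omega,b\rangle:=\res_\infty(\omega b)+\sum_{i\geq1}\res_{t_i}(\omega b).
\]
By the residue theorem, this vanishes when $b$ is a polynomial.

\section{Horizontal units}\label{sec:units}
\subsection{Preliminary notation}
We write $[v]$ for the principal part at $t$ of a vector of functions $v$. Put $\Phi_i:=\Phi(\theta)\Phi(\theta^q)\cdots\Phi(\theta^{q^{i-1}})$, so that $\tau^iv=\Phi_i\,v(\theta^{q^i})$. For $i\geq 1$, the matrix $\Phi_i$ has a pole of order $h$ at $t$. Fix $a\geq1$ with $q^a\geq h$. Since $\theta^{q^i}-t_i=(\theta-t)^{q^i}$, we have
\begin{equation}\label{eq:flat}
[\tau^iv]=[\Phi_i]\,v(t_i)\qquad\text{for }i\geq a\text{ and }v\text{ regular at }t_i .
\end{equation}
In particular $[\Phi_{i+1}]=[\Phi_i]\Phi(t_i)$, and the space
\[
P:=[\Phi_i]\,k^r
\]
does not depend on $i\geq a$. Let $d\leq r$ be its dimension. It is zero exactly when $h=0$.

\begin{Definition}[Horizontal vectors]
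Let $v$ be a vector of meromorphic functions on $|\theta|>1$, regular at $t_i$ for $i\geq1$. We call $v$ \emph{horizontal} if $[\tau^iv]\in\CI\otimes P$ for all $i\geq0$. We let $N$ be the space of horizontal vectors in $(\theta-t)^{-h}k[\theta]^r$, and put $N_0:=N\cap k[\theta]^r$.
\end{Definition}

By \eqref{eq:flat}, the condition is automatic for $i\geq a$. It holds for $1\leq i<a$ as soon as $v$ is divisible by
\[
g:=\prod_{1\leq i<a}(\theta-t_i)^h .
\]
Hence $gk[\theta]^r\subset N_0$, and taking principal parts gives $N/N_0\cong P$. Also $\tau N_0\subset N$.

\begin{Lemma}\label{lem:orthogonal}
If $\omega\in\Sel(M)$ and $v$ is horizontal, then $\res_{t_i}(\omega v)=0$ for all $i\geq0$.
\end{Lemma}
\begin{proof}
Let $X\ni\omega$ be finite-dimensional with $\tau^\star X=X$, and write $\omega=\tau^{\star i}\omega'$ with $\omega'\in X$. By \eqref{eq:adjoint} the residue equals $\res_t(\omega'\cdot\tau^iv)$. This only depends on $[\tau^iv]$, because $\omega'$ is regular at $t$. Choose $j\geq a$ such that $X$ has no pole at $t_j$, and write $[\tau^iv]=[\tau^jw]$ with $w\in\CI^r$. The residue is then $\res_{t_j}(\tau^{\star j}\omega'\cdot w)=0$.
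\end{proof}

\subsection{The unit module and the class module}
Fix $c>h$ such that $z^{c-1}\Phi$ has entries in $k[\![z]\!]$, and put $Z:=z^ck[\![z]\!]^r$. Then $N\cap Z=0$, and $\tau$ strictly increases the $z$-adic order on $Z$. The spaces
\[
H_0:=k(\!(z)\!)^r/(N_0+Z)\quad\text{and}\quad H_1:=k(\!(z)\!)^r/(N+Z)
\]
are finite-dimensional. The projection $\iota:H_0\to H_1$ is surjective, with kernel $N/N_0\cong P$.

\begin{Definition}[Horizontal units]
Let $\partial:=\iota-T\tau:H_0[T]\to H_1[T]$. The module of \emph{horizontal units} is $U:=\ker\partial$, and the \emph{horizontal class module} is $\Cl:=\coker\partial$. For a $k[T]$-module $Y$, we put $U(Y):=\ker(\partial\otimes_{k[T]}Y)$.
\end{Definition}

Since $\partial$ is surjective at $T=0$, the space $\Cl$ is finite-dimensional and $T$ is invertible on it. Consequently $U$ is free of rank $d$, and $U/TU=\ker\iota\cong P$.

\begin{Remark}
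If $h\leq1$, then $N_0=M_\cO$ and $N=M_\cO+k[\theta]\tau M_\cO$. These are the lattices describing integral regulated extensions in \cite{gazda-regulators}, which \cite{gazda-BW} compares with Taelman's modules. For $h>1$, horizontality is in general stronger than being regulated. It is an analogue of Griffiths transversality.
\end{Remark}

\begin{Proposition}[Duality]\label{prop:duality}
The space $\Sel(M)$ is finite-dimensional. The residue at $\infty$ identifies it with $\Hom_k(\Cl,k)$, with $T$ acting as $(\tau^\star)^{-1}$.
\end{Proposition}
\begin{proof}
The dual $H_1^\vee$ consists of the row vectors $\omega$ of formal differentials at $\infty$ such that $\res_\infty(\omega v)=0$ for all $v\in N+Z$. As $N\supset gk[\theta]^r$, such an $\omega$ lies in $g^{-1}k[\theta]^rd\theta$. So it is rational, with no constant pole.

We claim that $\Sel(M)\subset H_1^\vee$. Let $X$ be finite-dimensional with $\tau^\star X=X$. It is orthogonal to $N$ by Lemma~\ref{lem:orthogonal} and the residue theorem. It is orthogonal to $\tau^jZ$ for large $j$, hence to $Z$ by \eqref{eq:adjoint}. This proves the claim.

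A linear form on $H_1[T]$ is a sequence $(\omega_j)_{j\geq0}$ in $H_1^\vee$. It factors through $\Cl$ if and only if $\omega_j=\tau^\star\omega_{j+1}$ for all $j$. The initial terms of such sequences form a subspace $X\subset H_1^\vee$ which contains $\Sel(M)$ and satisfies $X\subset\tau^\star X$. Comparing dimensions, $\tau^\star$ is a bijection of $X$. So $X=\Sel(M)$, and each sequence is determined by its initial term.
\end{proof}

\subsection{The regulator}
Let $Y$ be $k[T]$, or a module of finite length over $k[T]$ or $\CI[T]$. By taking unions, what follows extends to torsion modules.

\begin{Lemma}\label{lem:representative}
Each element of $U(Y)$ has a representative $\xi\in Y(\!(z)\!)^r$, unique modulo $N_0\otimes Y$, such that
\[
m:=\xi-T\tau\xi\in N\otimes Y .
\]
The series $\xi$ converges on $|\theta|>|t|$, and is entire in $T$ if $Y=k[T]$. It extends meromorphically to $|\theta|>1$ and is horizontal. If it has no pole at $t$, then it has no pole on $|\theta|>1$.
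\end{Lemma}
\begin{proof}
Lift the element to a Laurent polynomial $\xi'$. Then $\xi'-T\tau\xi'=m+\varepsilon$ with $m\in N\otimes Y$ and $\varepsilon\in z^cY[\![z]\!]^r$. We take $\xi:=\xi'-\sum_{i\geq0}T^i\tau^i\varepsilon$. Uniqueness holds because $N\cap Z=0$ and $1-T\tau$ is injective on $z^cY[\![z]\!]^r$.

The vector $\varepsilon$ is rational, with poles only at $0$ and $t$. On a region $|\theta|\geq\rho'>|t|$, with $T$ bounded, there is a constant $\kappa$ such that $|\varepsilon|\leq\kappa|\theta|^{-c}$ and $|\Phi|\leq\kappa|\theta|^{c-1}$. Hence $|\tau^i\varepsilon|\leq\kappa^{i+1}|\theta|^{-q^i}$, which gives the convergence.

The equation $\xi=m+T\tau\xi$ continues $\xi$ to $|\theta|>1$. It shows that $\xi$ is regular at $x\neq t$ whenever it is regular at $x^q$, whence the last assertion. Finally,
\begin{equation}\label{eq:iterate}
\xi=\sum_{i<a}T^i\tau^im+T^a\tau^a\xi ,
\end{equation}
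so $\xi$ is horizontal by \eqref{eq:flat}.
\end{proof}

By a representative we always mean one as in Lemma~\ref{lem:representative}. The \emph{regulator} of an element of $U(Y)$ is $\Reg(\xi):=[\xi]$. By \eqref{eq:iterate},
\begin{equation}\label{eq:regulator}
\Reg(\xi)=\sum_{i<a}T^i[\tau^im]+T^a[\Phi_a]\,\xi(t_a).
\end{equation}
For $Y=k[T]$, this is a $k[T]$-linear map $R$ from $U$ to entire functions with values in $\CI\otimes P$. At $T=0$ it is the isomorphism $U/TU\cong P$. We choose bases so that its matrix $R(T)$ satisfies $R(0)=1$.

For $\lambda\in\CI^\times$, put $Q:=\CI[T][(T-\lambda)^{-1}]/\CI[T]$ and
\[
\Ker_\lambda:=\ker\bigl(R:U\otimes_{k[T]}Q\longrightarrow P\otimes Q\bigr).
\]
Since $\det R\neq0$, this map is surjective and $\dim\Ker_\lambda=\ord_{T=\lambda}\det R(T)$. We put $\Sel(M)_\lambda:=0$ when $\lambda\notin k$.

\begin{Proposition}\label{prop:sequence}
For $\lambda\in\CI^\times$, there is an exact sequence
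\[
0\longrightarrow\Ker_\lambda\longrightarrow B_\lambda\xrightarrow{\ b\mapsto\langle-,b\rangle\ }\Hom_k(\Sel(M)_\lambda,\CI)\longrightarrow0 .
\]
The first map sends the element represented by $\xi=\sum_{i\geq1}\xi_i(T-\lambda)^{-i}$ to $\xi_1$ minus its polynomial part.
\end{Proposition}
\begin{proof}
We first identify $B_\lambda$ with the kernel of $\Reg$ on $U(Q)$. If $\Reg(\xi)=0$, then $\xi$ converges on $|\theta|>1$. Removing its polynomial part gives $b\in B\otimes_{\CI}Q$, and $b=T\bar\tau b$ by \eqref{eq:taubar}. If $b=0$, then $\xi$ is a horizontal polynomial, so it represents zero.

Conversely, let $b=T\bar\tau b$. Subtract a polynomial from $b$ to get a vector $\xi$ divisible by $g$. It is horizontal and regular at $t$. By \eqref{eq:taubar}, the horizontal vector $\xi-T\tau\xi$ lies in $N\otimes Q$. So $\xi$ represents an element of $\ker(\Reg)$ mapping to $b$.

Writing $b=\sum_ib_i(T-\lambda)^{-i}$, the equation $b=T\bar\tau b$ reads $(1-\lambda\bar\tau)b_i=\bar\tau b_{i+1}$ for all $i\geq 1$. As $\bar\tau$ is invertible on $B_\lambda$, the map $b\mapsto b_1$ is a bijection from its solutions to $B_\lambda$.

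Next, tensor $\partial$ with $0\to\CI[T]\to\CI[T][(T-\lambda)^{-1}]\to Q\to0$. The snake lemma and Proposition~\ref{prop:duality} give an exact sequence
\[
0\longrightarrow U\otimes_{k[T]}Q\longrightarrow U(Q)\longrightarrow\Hom_k(\Sel(M)_\lambda,\CI)\longrightarrow0 .
\]
Since $\Reg$ is already surjective on the first term, the sequence stays exact when its first two terms are replaced by the kernels of $\Reg$. The connecting map sends $\xi$ to the class of $-\tau\xi_1$, that is, to $\omega\mapsto-\res_\infty(\tau^\star\omega\cdot\xi_1)$. If $\Reg(\xi)=0$, this equals $-\langle\tau^\star\omega,b_1\rangle$ by Lemma~\ref{lem:orthogonal}. We conclude because $-\tau^\star$ is an automorphism of $\Sel(M)_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
By Propositions~\ref{prop:trace} and~\ref{prop:sequence}, the two sides are entire functions on $\CI$ with the same zeros and multiplicities. They are therefore proportional, and both equal $1$ at $T=0$.
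\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
\subsection{Galois groups and pure periods}
A \emph{Mahler module} is a finite-dimensional $k(\theta)$-vector space with an operator of the form \eqref{eq:tau}, for any invertible matrix. It is \emph{constant} if the matrix can be chosen over $k$. Mahler modules form a Tannakian category over $k$. As $k$ is algebraically closed, the Tannakian subcategory $\langle X\rangle$ generated by one object $X$ has a fibre functor $\fib$ over $k$ \cite[6.20]{deligne}. Its automorphism group scheme is the \emph{Galois group} of $X$. The Galois group of a constant module is commutative.

We write $X^{[p^i]}$ for the \emph{Frobenius twist} of $X$, obtained by raising the entries of its matrix to the power $p^i$. Since $X^{[p]}$ is the image of the symmetric tensors in $\mathrm{Sym}^pX$, twisting commutes with $\fib$.

\begin{Lemma}\label{lem:twist}
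\begin{enumerate}[label=$(\roman*)$]
\item\label{item:equiv} The functor $X\mapsto X^{[q]}$ is an autoequivalence of the category of Mahler modules.
\item\label{item:points} Let $G$ be the Galois group of $X$. For objects of $\langle X\rangle$, every $G(k)$-stable subspace comes from a subobject, and every $G(k)$-equivariant linear map comes from a morphism.
\item\label{item:distinct} If $M$ is a simple Mahler motive with $h>0$, then the $M^{[p^i]}$ are simple, nonconstant and pairwise non-isomorphic.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $\varphi$ be the automorphism of $k(\theta)$ which fixes $\theta$ and is the $q$-th power on $k$. If $X$ has matrix $\Psi$, then $X^{[q]}$ has matrix $\varphi(\Psi)(\theta^q)$. The matrix $\varphi(\Psi)$ is a natural isomorphism from $X^{[q]}$ to the module with matrix $\varphi(\Psi)$. This proves \ref{item:equiv}.

A high power of the Frobenius morphism of $G$ has reduced image. So if a subspace is $G(k)$-stable, its $q^i$-th twist is $G$-stable for large $i$. By \ref{item:equiv}, the subspace itself comes from a subobject. Applying this to graphs completes the proof of \ref{item:points}.

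By \ref{item:points}, the representation $\fib(M)$ of $G(k)$ is irreducible, hence so are its twists. For a Mahler module with matrix $\Psi$, consider the order of the pole of $\Psi(\theta)\cdots\Psi(\theta^{q^{2j-1}})$ at $t_{-j}$. A change of basis is regular and invertible at $t_{\pm j}$ for large $j$, so it does not affect these orders for large $j$. For $M^{[p^i]}$ they equal $p^ihq^j$, and for a constant module they vanish. This proves \ref{item:distinct}.
\end{proof}

A \emph{solution} of $X$ is a $\tau$-fixed element $y$ of $X\otimes_{k(\theta)}k(\!(z)\!)$. Evaluation at $y$ is a map $X^\vee\to k(\!(z)\!)$ compatible with $\theta\mapsto\theta^q$. Hence the $k(\theta)$-span of the coordinates of $y$ is a Mahler module, and a quotient of $X^\vee$.

\begin{Definition}[Trivial classes]\label{def:trivial}
Let $\cC$ be the Tannakian category generated by $M$ and the constant modules. We call $f\in k(\!(z)\!)$ a \emph{pure period} if some power $f^{p^i}$ lies in the $k(\theta)$-span of the coordinates of a solution of an object of $\cC$. For $\lambda\in k^\times$, let $\Per_\lambda$ be the space of vectors $\xi\in k(\!(z)\!)^r$ of pure periods such that $(1-\lambda\tau)^j\xi\in M$ for some $j$. We put
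\[
\Triv_\lambda(M):=B_\lambda\cap(\CI\otimes\Per_\lambda)\subset\CI(\!(z)\!)^r ,
\]
and we let $\langle\,,\rangle_\lambda$ be the restriction of $\langle\,,\rangle$ to $\Sel(M)_\lambda\times\Triv_\lambda(M)$.
\end{Definition}

The space $\Per_\lambda$ is $\tau$-stable and contains $M$. We shall use the following theorem.

\begin{Theorem}[Fernandes \cite{fernandes}]\label{thm:fernandes}
Let $\mathbb{K}\subset k$ be a finite extension of $\bF(t)$. Let $f=(f_1,\dots,f_n)$ be a vector of series in $\mathbb{K}[\![z]\!]$, convergent near $0$, such that $f(z^q)=\Psi(z)f(z)$ with $\Psi\in\GL_n(\mathbb{K}(z))$. Let $\alpha\in k$ satisfy $0<|\alpha|<1$, and assume that no $\alpha^{q^i}$, $i\geq0$, is a pole of $\Psi$ or of $\Psi^{-1}$. Then
\[
\trdeg_{k}k(f_1(\alpha),\dots,f_n(\alpha))=\trdeg_{k(z)}k(z)(f_1,\dots,f_n).
\]
\end{Theorem}

\subsection{Non-degeneracy of the regulator}
\begin{Theorem}\label{thm:nondegenerate}
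Let $M$ be simple and let $\lambda\in k^\times$. The representatives of the elements of $\Ker_\lambda$ have their coefficients $\xi_i$ in $\CI\otimes\Per_\lambda$.
\end{Theorem}

There is nothing to prove if $h=0$, as then $U=0$. We assume $h>0$ and write $M(\lambda):=(M,\lambda\tau)$. The proof has five steps. The first two deal with the possibility that $M$ is induced from a constant field extension of degree divisible by $p$.

\paragraph{Step 1. A grading.}
The operator $\tau$ acts on $\End_{k(\theta)}(M)$ by $\tau(b):=\Phi\,b(\theta^q)\,\Phi^{-1}$. Let $\mathcal{A}$ be the generalized kernel of $1-\tau$, that is, the union of the fixed algebras of the $\tau^{p^j}$. Fixed vectors which are independent over $k$ are independent over $k(\theta)$. So $\mathcal{A}$ is a finite-dimensional $k$-algebra, on which $\tau$ is a unipotent automorphism.

By Schur's lemma $\mathcal{A}^\tau=k$. The radical of $\mathcal{A}$ thus has no nonzero fixed vector, so it vanishes. The simple factors of $\mathcal{A}$ are permuted transitively by $\tau$, so $\mathcal{A}\cong\Mat_\nu(k)^n$ with $n$ a power of $p$. By the Skolem--Noether theorem, $\mathcal{A}^\tau$ is isomorphic to the centralizer of a matrix in $\Mat_\nu(k)$. This forces $\nu=1$. Hence
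\[
\mathcal{A}=\bigoplus_{i\in\bZ/n}ke_i,\qquad\tau(e_i)=e_{i+1},
\]
for orthogonal idempotents $e_i$.

By Lemma~\ref{lem:orbit}, the finite poles of the $e_i$ are constant. So the lattice $\sum_ie_iM_\cO$ again defines a Mahler motive, and it agrees with $M_\cO$ at nonconstant points. Passing to it does not change $P$ or $\Per_\lambda$, and it enlarges $N$ and $N_0$. The representatives of elements of $\Ker_\lambda$ remain such. We may therefore assume that the basis of $M_\cO$ is adapted to $M=\bigoplus_ie_iM$. Then $P$, $N$, $N_0$ and $Z$ are $\bZ/n$-graded. Give $T$ the degree $-1$. Then $T\tau$ has degree zero, $U$ is graded, and the regulator preserves degrees.

\paragraph{Step 2. A non-split deformation.}
Put $s:=T^n-\lambda^n=(T-\lambda)^n$ and fix $\ell\geq2$. The ring $Y:=k[T]/(s^\ell)$ is graded, and its part of degree zero is $D:=k[s]/(s^\ell)$. Since $T$ is a unit in $Y$, every graded $Y$-module is obtained from its part of degree zero by extension of scalars. Consider the parts of degree zero
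\[
V:=(U\otimes_{k[T]}Y)^0,\qquad P_D:=(P\otimes Y)^0,\qquad\bM:=(M\otimes Y)^0 .
\]
The first two are free of rank $d$ over $D$. As $Q$ is the union of the modules $\CI\otimes Y$ for varying $\ell$, it suffices to study the kernel of
\begin{equation}\label{eq:RD}
R:\CI\otimes V\longrightarrow\CI\otimes P_D .
\end{equation}
With the operator $T\tau$, the space $\bM$ is a Mahler module in $\cC$ with an action of $D$. Setting $T=\lambda$ gives $\bM/s\bM\cong M(\lambda)$.

\begin{Lemma}\label{lem:nonsplit}
The extension $\bM/s^2\bM$ of $M(\lambda)$ by itself does not split.
\end{Lemma}
\begin{proof}
Identify $\bM$ with $M\otimes D$ through the subspaces $e_iM\cdot T^i$, $0\leq i<n$. Its operator becomes
\[
\bigl(1+(T^n-1)e_0\bigr)\tau=(1+\lambda^{-n}se_0)\,\tau',\qquad\text{where }\tau':=\bigl(1+(\lambda^n-1)e_0\bigr)\tau .
\]
Conjugation by $\sum_{0\leq i<n}\lambda^ie_i$ fixes $e_0$ and turns $\tau'$ into $\lambda\tau$. A splitting would thus give $b\in\End_{k(\theta)}(M)$ with $e_0=b-\tau(b)$. Then $b\in\mathcal{A}$. This is impossible, because the coordinates of $b-\tau(b)$ on the $e_i$ have sum zero.
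\end{proof}

\paragraph{Step 3. Kummer theory.}
Choose representatives of degree zero for a basis of $V$, and extend $D$-linearly. We get $D$-linear maps $v\mapsto\xi_v$ and $v\mapsto m_v=\xi_v-T\tau\xi_v\in\bM$. Consider the Mahler module
\[
\cE:=\Hom_D(V,\bM)\oplus k(\theta),\qquad\tau(f,1):=(T\tau f+m,1).
\]
It is an extension of the unit object by $\Hom_D(V,\bM)\cong\bM^d$, and $(\xi,1)$ is a solution of it.

Let $G$ be the Galois group of $\cE$. Put $\Lambda:=\fib(M(\lambda))$ and $\bL:=\fib(\bM)$. By exactness of $\fib$, the $D$-module $\bL$ is free of rank $r$, hence injective. The group
\[
W:=\ker\bigl(G(k)\to\GL(\bL)\bigr)
\]
is a closed $G(k)$-stable subgroup of the vector group $\Hom_D(V,\bL)$. It acts by translations on the fibre $\mathbf{A}\subset\fib(\cE)$ above $1$. Put
\[
V_0:=\{v\in V\mid w(v)=0\text{ for all }w\in W\},\qquad\bH:=\Hom_D(V/V_0,\bL).
\]

\begin{Proposition}\label{prop:kummer}
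\begin{enumerate}[label=$(\roman*)$]
\item\label{item:V0} If $v\in V_0$, then $\xi_v\in\Per_\lambda\otimes Y$.
\item\label{item:W} We have $W=\bH$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Let $v\in V_0$, and let $\cE_v$ be the pushout of $\cE$ along evaluation at $v$. The group $W$ acts trivially on $\fib(\cE_v)$. So the scheme-theoretic kernel of $G\to\GL(\bL)$ acts trivially on a high Frobenius twist of it. That twist of $\cE_v$ therefore lies in $\langle\bM\rangle\subset\cC$. As $(\xi_v,1)$ is a solution of $\cE_v$, the coordinates of $\xi_v$ are pure periods. Moreover $(1-\lambda\tau)\xi_v=m_v+(T-\lambda)\tau\xi_v$, and $T-\lambda$ is nilpotent in $Y$. So a power of $1-\lambda\tau$ maps $\xi_v$ into $M\otimes Y$. This proves \ref{item:V0}.

By definition $W\subset\bH$. Suppose that the inclusion is strict. A proper closed subgroup of a vector group is killed by a nonzero additive polynomial. So the additive polynomials vanishing on $W$ form a nonzero $G(k)$-subrepresentation of
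\[
\bigoplus_{i\geq0}(\bH^\vee)^{[p^i]} .
\]
The composition factors of the $i$-th summand are all isomorphic to $(\Lambda^\vee)^{[p^i]}$. These are pairwise non-isomorphic, by Lemma~\ref{lem:twist} applied to $M(\lambda)$. Hence an irreducible subrepresentation lies in a single summand. Extracting $p^i$-th roots, we find a nonzero $G(k)$-equivariant linear map $f:\bH\to\Lambda$ with $f(W)=0$.

We claim that $f(s\bH)=0$. Since $\bH$ is a direct sum of representations $\bL/s^j\bL$, it suffices to show that any equivariant map $f':\bL\to\Lambda$ kills $s\bL$. If not, let $j\geq1$ be maximal with $f'(s^j\bL)\neq0$. Then $f'\circ s^{j-1}$ factors through $\bL/s^2\bL$ and is nonzero on $s\bL/s^2\bL\cong\Lambda$. By Lemma~\ref{lem:twist}\ref{item:points}, this splits $\bM/s^2\bM$, contrary to Lemma~\ref{lem:nonsplit}.

Let $V_1$ be the kernel of $s$ on $V/V_0$. As $\bL$ is injective over $D$, restriction identifies $\bH/s\bH$ with $\Hom_D(V_1,\bL)=\Hom_k(V_1,\Lambda)$. By Schur's lemma, $f$ is the evaluation at a nonzero element of $V_1$. A lift of this element is killed by $W$ but does not lie in $V_0$, a contradiction.
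\end{proof}

\paragraph{Step 4. Algebraic independence.}
Identify $(k^r\otimes Y)^0$ with $D^r$. The values $\xi_v(t_a)$ define a point
\[
y\in\CI\otimes\Hom_D(V,D^r).
\]
Let $y_0$ be its restriction to $V_0$. We write $k(y_0)\subset k(y)$ for the fields generated by their coordinates in $k$-bases.

\begin{Proposition}\label{prop:generic}
We have $\trdeg_{k(y_0)}k(y)=r\dim_k(V/V_0)$. In other words, $y$ is a generic point over $k(y_0)$ of the affine space of all $D$-linear extensions of $y_0$ to $V$.
\end{Proposition}
\begin{proof}
Let $\mathcal{R}\subset k(\!(z)\!)$ be the $k(\theta)$-algebra generated by the coordinates of all the $\xi_v$. Let $\mathcal{R}_0$ be the subalgebra obtained from the $v\in V_0$. The elements of $\mathcal{R}$ of degree at most $j$ in the generators form a quotient of $\mathrm{Sym}^j\cE^\vee$. Applying $\fib$ and passing to the limit, we obtain a $k$-algebra $\fib(\mathcal{R})$. It is the coordinate ring of a $G$-stable closed subscheme $\mathbf{X}\subset\mathbf{A}$. Likewise, its subalgebra $\fib(\mathcal{R}_0)$ is the coordinate ring of the schematic image $\mathbf{X}_0$ of $\mathbf{X}$ in $\mathbf{A}/\bH$.

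By Proposition~\ref{prop:kummer}\ref{item:W}, the set $\mathbf{X}(k)$ is stable under translation by $\bH$. Hence $\dim\mathbf{X}=\dim\mathbf{X}_0+\dim\bH$. The functor $\fib$ preserves dimensions, and so it preserves the Hilbert functions of the filtrations by degree. Therefore
\[
\trdeg_{k(\theta)}\mathcal{R}-\trdeg_{k(\theta)}\mathcal{R}_0=\dim\bH=r\dim_k(V/V_0).
\]

We now apply Theorem~\ref{thm:fernandes} at $\alpha=1/t_a$, once to the solution $(\xi,1)$ of $\cE$ and once to its image in the pushout of $\cE$ along $\Hom_D(V,\bM)\to\Hom_D(V_0,\bM)$. We first multiply them by a power of $z$, so as to obtain power series. By Lemma~\ref{lem:representative} and its proof, these series converge near $z=0$ and have coefficients in a finite extension of $\bF(t)$. At the points $t_i$ with $i\geq a$, the $m_v$ are regular, and $\Phi$ is regular and invertible. So the matrices of both systems are regular and invertible there. We obtain $\trdeg_kk(y)=\trdeg_{k(\theta)}\mathcal{R}$ and $\trdeg_kk(y_0)=\trdeg_{k(\theta)}\mathcal{R}_0$, and the proposition follows.
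\end{proof}

\paragraph{Step 5. The rank of the regulator.}
By \eqref{eq:regulator}, the map \eqref{eq:RD} has the form
\[
R=\mu+\pi\circ y .
\]
Here $\mu:V\to P_D$ and $\pi:=T^a[\Phi_a]:D^r\to P_D$ are $D$-linear and defined over $k$, and $\pi$ is surjective. For the rest of this step we extend scalars to $\CI$ without changing the notation. Let $J$ be the kernel of $R$ on $V_0$.

We claim that $R|_{V_0}$ has a $D$-linear extension $R':V\to P_D$ with kernel exactly $J$. The module $V/J$ is generated by $d$ elements, so its socle has dimension at most $d$. The socle of $P_D$ has dimension $d$. Hence the injection $V_0/J\to P_D$ extends to an injection on the sum of $V_0/J$ and the socle of $V/J$. It extends further to $V/J$, because $P_D$ is an injective module. The result is injective on the socle, hence injective. This proves the claim.

As $P_D$ is free, $\pi$ has a section. So $R'=\mu+\pi\circ y'$ for some extension $y'$ of $y_0$. The minors of the matrix of $\mu+\pi\circ y'$ are polynomials in $y'$ with coefficients in $k$. By Proposition~\ref{prop:generic}, a minor which does not vanish at $y'$ does not vanish at $y$. Therefore $\dim\ker R\leq\dim\ker R'=\dim J$, and so $\ker R=J\subset V_0$. Together with Proposition~\ref{prop:kummer}\ref{item:V0}, this proves Theorem~\ref{thm:nondegenerate}. \qed

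\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:trace} and~\ref{prop:sequence},
\[
\ord_{T=\lambda}L(M,T)=\dim\Sel(M)_\lambda+\dim\Ker_\lambda ,
\]
and $\Ker_\lambda$ is identified with the orthogonal of $\Sel(M)_\lambda$ in $B_\lambda$. Since $\CI\otimes\Per_\lambda$ contains the polynomials, Theorem~\ref{thm:nondegenerate} shows that this orthogonal lies in $\Triv_\lambda(M)$. Hence $\dim\Ker_\lambda=\dim\Triv_\lambda(M)-\rk\,\langle\,,\rangle_\lambda$.
\end{proof}

\section{Trivial zeros and Hodge classes}\label{sec:trivial}
In this section $M$ is simple and $h>0$, except in the proof of Corollary~\ref{cor:finite}.

\begin{Lemma}\label{lem:homothety}
If $\ord_t\det\Phi\neq0$, or if $\lambda^r\delta$ is not a root of unity, then the Galois group $G$ of $M(\lambda)$ contains all homotheties.
\end{Lemma}
\begin{proof}
Suppose that $\det M(\lambda)$ has finite order. Then a power of $\lambda^r\det\Phi$ has the form $f(\theta)/f(\theta^q)$. Such a function has leading coefficient $1$ and is killed by $\sum_iq^i\ord_{t_i}$. So $\lambda^r\delta$ is a root of unity and $\ord_t\det\Phi=0$, contrary to the hypothesis.

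The determinant is therefore nontrivial on the identity component of $G_{\mathrm{red}}$. This component is reductive, because $G(k)$ acts faithfully and irreducibly. So its connected center has a cocharacter on which the determinant is nontrivial. The product of the finitely many $G(k)$-conjugates of this cocharacter is nontrivial and central. By Schur's lemma, it acts by homotheties.
\end{proof}

\begin{Proposition}\label{prop:betti}
If the Galois group of $M(\lambda)$ contains a homothety of ratio in $k^\times\setminus\{1\}$, then $\Per_\lambda\subset\Bet_\lambda\oplus M$.
\end{Proposition}
\begin{proof}
The sum is direct, since otherwise $M$ would contain a constant subobject, contrary to Lemma~\ref{lem:twist}\ref{item:distinct}.

Let $\xi\in\Per_\lambda$, put $\xi_i:=(1-\lambda\tau)^i\xi$, and choose $j\geq1$ with $\xi_j\in M$. For $i<j$ we have $\xi_i=\lambda\tau(\xi_i+\dots+\xi_{j-1})+\xi_j$. So $(\xi_0,\dots,\xi_{j-1},1)$ is a solution of an extension $\cE$ of the unit object by $M':=M(\lambda)\otimes_{k(\theta)}X_0$, where $X_0$ is a unipotent constant module.

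Let $X\subset k(\!(z)\!)$ be the span of the coordinates of this solution. The map $\cE^\vee\to X\oplus M'^\vee$ is injective. Since $k(\!(z)\!)$ is separable over $k(\theta)$, the twist $X^{[q^i]}$ is the span of the $q^i$-th powers of these coordinates. It thus lies in $\cC$ for large $i$. Hence $\cE^{[q^i]}$ lies in $\langle M(\lambda)\oplus X_1\rangle$ for some constant module $X_1\supset X_0$.

Lift the homothety to a $k$-point $\gamma$ of the Galois group of $M(\lambda)\oplus X_1$. It is central, because the Galois group of $X_1$ is commutative. Moreover $\gamma-1$ is invertible on $\fib(M'^{[q^i]})$. So the fixed line of $\gamma$ splits $\cE^{[q^i]}$, and $\cE$ splits by Lemma~\ref{lem:twist}. A splitting is a rational solution $(v_0,\dots,v_{j-1},1)$. Subtracting it from our solution gives $\xi-v_0\in\Bet_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Lemma~\ref{lem:homothety} and Proposition~\ref{prop:betti}, each $b\in\Triv_\lambda(M)$ is uniquely a sum $\xi(b)+v(b)$, with $\xi(b)\in\CI\otimes\Bet_\lambda$ and $v(b)\in\CI\otimes M$. By \eqref{eq:taubar}, the operator $\bar\tau$ is a bijection of $\Triv_\lambda(M)$, and
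\[
v(\bar\tau b)\equiv\tau v(b)\pmod{(\theta-t)^{-h}\CI[\theta]^r}.
\]
Lemma~\ref{lem:orbit} then shows that the finite poles of the $v(b)$ are constant. The series $b$ converges on $|\theta|>1$, by the proof of Proposition~\ref{prop:sequence}. Hence $\xi(b)\in\Hdg_\lambda$. The congruence also shows that the principal parts of $v(b)$ define an element of $\CI\otimes\Bad_\lambda$. If both components vanish, then $b$ is a polynomial in $B$, so $b=0$. This gives the embedding.

If $\Bad_\lambda\neq0$, it contains an eigenvector of $\tau$. Represent it by $v\in M$ with only constant finite poles. The strictly larger lattice $M_\cO+k[\theta]v$ then defines a Mahler motive. So $\Bad_\lambda=0$ when $M_\cO$ is maximal, and the last assertion follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
It suffices to treat a simple Mahler motive $M$. If $h=0$, then $L(M,T)$ is a polynomial by Theorem~\ref{thm:class}. Assume $h>0$.

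A nonzero $f\in k(\!(z)\!)$ cannot satisfy $f(z^q)=\beta f(z)$ with $\beta\in k\setminus\{1\}$. By the usual argument with a minimal relation, eigenvectors of $\tau$ in $k(\!(z)\!)^r$ with distinct eigenvalues are therefore independent over $k(\!(z)\!)$. So $\Bet_\lambda=0$ for all but finitely many $\lambda$.

Next let $v\in\Bad$ satisfy $v=\lambda\tau v$. Consider a Frobenius orbit in $\overline{\bF}$ on which $v$ is nonzero. Let $e\geq1$ be the largest order of a pole of $v$ on this orbit, attained at $x^q$. Then $\tau v$ has a pole of order at least $qe-\ord_x\det\Phi$ at $x$, so that $(q-1)e\leq\ord_x\det\Phi$. Thus all such $v$ lie in one finite-dimensional space, and $\Bad_\lambda=0$ for all but finitely many $\lambda$.

Consequently, if $\lambda\in k$ has large absolute value, the spaces $\Sel(M)_\lambda$, $\Bet_\lambda$ and $\Bad_\lambda$ vanish, and $\lambda^r\delta$ is not a root of unity. Theorems~\ref{thm:main} and~\ref{thm:local} then give $L(M,\lambda)\neq0$. The algebraic zeros thus lie in a bounded disc, where a nonzero entire function has only finitely many zeros.
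\end{proof}

\end{document}
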